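# Tropical localization and symplectomorphic surfaces of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two complete intersection surfaces with the same numerical invariants become symplectomorphic once the same large entry is appended to both multidegrees. In particular, complete intersection surfaces of different multidegrees can be diffeomorphic. We also prove that the diffeomorphic $abc$-surfaces of Catanese and Wajnryb are symplectomorphic. Hence the canonical symplectic structure of a simply connected surface of general type does not determine its deformation type.

## 1 Introduction

In this paper we ask how much of the algebraic geometry of a simply connected surface is remembered by its symplectic structure. A *multidegree* is an unordered tuple $\mathbf d=(d_1,\dots,d_r)$ of integers $d_i\ge 2$. We write $Y_{\mathbf d}\subset\mathbb{CP}^{r+2}$ for a smooth complete intersection surface of this multidegree, with the Fubini–Study form. By Moser's theorem, this symplectic manifold does not depend on the equations. Set
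$$d=\prod d_i,\qquad k=\sum (d_i-1)-3,\qquad p=\sum(d_i^2-1)-3. \tag{1.1}$$
The canonical bundle is $\mathcal O(k)$, the signature is $-pd/3$, and the Euler characteristic is $(k^2+p)d/2$. We call two multidegrees *numerically equivalent* if they have the same $d$, $k$ and $p$.

Sullivan's conjecture (see [9]) predicts that the degree, Pontryagin classes and Euler characteristic of a complete intersection determine its diffeomorphism type. In complex dimension at least three, surgery gives many diffeomorphic pairs [17]. There the conjecture holds when the degree is divisible by high powers of small primes [16].

For surfaces, surgery gives only homeomorphisms, and homeomorphic complete intersections need not be diffeomorphic [10]. To our knowledge, it has been open whether two different multidegrees ever give diffeomorphic surfaces. We prove a stable and symplectic form of Sullivan's conjecture for surfaces.

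**Theorem 1.1.** *If $\mathbf d$ and $\mathbf e$ are numerically equivalent, then $Y_{(\mathbf d,m)}$ and $Y_{(\mathbf e,m)}$ are symplectomorphic for all sufficiently large $m$.*

A known solution of the numerical conditions is $\mathbf d=(2,2,11,21)$ and $\mathbf e=(6,7,22)$, for which $(d,k,p)=(924,29,563)$. Concatenating $j$ copies of $\mathbf d$ with $n-j$ copies of $\mathbf e$ gives $n+1$ numerically equivalent multidegrees.

**Corollary 1.2.** *There are arbitrarily large collections of symplectomorphic complete intersection surfaces with pairwise different multidegrees.*

Our second result concerns deformation types. On a surface with ample canonical bundle, a Kähler form in the canonical class defines the *canonical symplectic structure*. Catanese [6] showed that Manetti's surfaces [18] are canonically symplectomorphic although they are not deformation equivalent. These surfaces are not simply connected.

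Catanese and Wajnryb [8] found simply connected surfaces $S_{a,b,c}$, recalled in Section 5, which are diffeomorphic but not deformation equivalent. Whether they are canonically symplectomorphic was left open. Catanese, Lönne and Wajnryb [7] distinguished them by a braid monodromy invariant and suggested that they might not be.

**Theorem 1.3.** *If $a,b,c-1\ge 2$, then $S_{a,b,c}$ and $S_{a+1,b,c-1}$ are canonically symplectomorphic.*

Together with Theorem 5.1(2) below, this gives the following.

**Corollary 1.4.** *For every $n$ there are $n$ simply connected surfaces with ample canonical bundle which are canonically symplectomorphic and pairwise not deformation equivalent.*

Both proofs use Abouzaid's *tropical localization* [1, Section 4]. One multiplies monomials of a defining equation by cutoff functions which vary only where those monomials are negligible. The zero set is no longer complex, but its symplectomorphism type is unchanged. It now consists of pieces, each of which sees only some of the monomials, and we compare different surfaces piece by piece.

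The paper is organized as follows. Section 2 determines the vanishing cycles of a hyperplane pencil on $Y_{\mathbf d}$. Section 3 shows that high powers of numerically equivalent pencils are Hurwitz equivalent. Section 4 localizes the last equation of $Y_{(\mathbf d,m)}$ and proves Theorem 1.1. Section 5, which is independent of Sections 2 and 3, proves Theorem 1.3.

Several ideas besides localization come from earlier work. Section 2 rests on theorems of Calderon, Portilla Cuadrado and Salter [5, 19]. Banerjee and Salter [4] treat the monodromy of closed complete intersection curves, whereas we need the version with boundary. Section 3 adapts the Conway–Parker argument (see [12]) and Auroux's stable classification of Lefschetz fibrations [3]. The interpolation of forms in Section 4 follows Thurston and Gompf [13].

Our argument gives no explicit bound for $m$ and does not decide whether $Y_{\mathbf d}$ and $Y_{\mathbf e}$ themselves are diffeomorphic. We also make no claim about the deformation types of the surfaces in Theorem 1.1.

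## 2 Vanishing cycles of complete intersections

### 2.1 Background

Let $\Sigma$ be a compact connected oriented surface with nonempty boundary and a framing $\phi$, that is, a nowhere vanishing vector field or $1$-form. A simple closed curve is *admissible* if it is nonseparating and has winding number zero. We write $\mathrm{Mod}(\Sigma)[\phi]$ for the group of mapping classes which fix the boundary and preserve $\phi$ up to homotopy relative to the boundary. The Dehn twist about $a$ is denoted $T_a$.

We quote three results. The second part of the first is the stabilization step of [5, Theorem B].

**Theorem 2.1** (Calderon–Salter [5]). *Assume that $\Sigma$ has genus at least $5$.*

1. *The group $\mathrm{Mod}(\Sigma)[\phi]$ is generated by the twists about admissible curves, and it acts transitively on these curves.*
2. *Let $\Sigma^+$ be a framed surface obtained from $\Sigma$ by attaching a $1$-handle. Let $a$ be a curve of winding number zero which runs once over the handle and meets $\Sigma$ in one nonseparating arc. Then $T_a$ and $\mathrm{Mod}(\Sigma)[\phi]$ generate $\mathrm{Mod}(\Sigma^+)[\phi]$.*

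**Theorem 2.2** (Portilla Cuadrado–Salter [19]). *Consider an isolated plane curve singularity, not of type $A$ or $D$, whose Milnor fibre has genus at least $5$. Its vanishing cycles are exactly the curves which are admissible for the framing by the residue form.*

**Theorem 2.3** (Randal-Williams [20]). *In a stable range, which includes degree $2$ when the genus is at least $16$, the integral homology of $\mathrm{Mod}(\Sigma)[\phi]$ is that of a component of $\Omega^\infty\Sigma^{-2}\mathbb S$, where $\mathbb S$ is the sphere spectrum.*

This component has $\pi_1=\pi_3^s=\mathbb Z/24$ and $\pi_2=\pi_4^s=0$. Since $H_2(\mathbb Z/24;\mathbb Z)=0$, Hopf's exact sequence gives
$$H_2(\mathrm{Mod}(\Sigma)[\phi];\mathbb Z)=0\qquad\text{in genus at least }16. \tag{2.1}$$

### 2.2 Pencils

We use the pencil $t=x_1/x_0$ on $Y_{\mathbf d}$, and write points of the chart $x_0=1$ as $(t,y)$ with $y\in\mathbb C^{r+1}$. Let
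$$C=\{f_1=\dots=f_r=0\}\subset\mathbb C^{r+1},\qquad \deg f_i=d_i,$$
be an affine curve whose closure $\bar C$ is a smooth complete intersection transverse to the hyperplane at infinity. It has $d$ ends, and its genus $g$ satisfies $2g-2=d(k+1)$. We identify $C$ with a compact core $\Sigma$ whenever convenient.

The residue form $dy/(df_1\cdots df_r)$ frames $C$. It vanishes to order $k+1$ at each point at infinity.

Let $\mathcal P(C)$ be the affine space of tuples $F_i(t,y)$ of degree at most $d_i$ with $F_i(0,y)=f_i(y)$. The tuples which define a smooth projective surface on which $t$ is a Lefschetz pencil form a nonempty Zariski open subset. This subset is connected. Hence the set $V(C)$ of curves in $C$ which vanish a along some path in the $t$-plane does not depend on the pencil. The set $V(C)$ is invariant under the twists about its own elements.

Every vanishing cycle has winding number zero, since the residue form has simple poles on the branches of a node. Vanishing cycles are conjugate up to sign in $H_1(\bar C)$, and they generate this group because $Y_{\mathbf d}$ is simply connected. They are therefore nonseparating when $g>0$, and so they are admissible.

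A distinguished system of paths gives a word $A=a_1\cdots a_N$ in $V(C)$ with
$$T_{a_1}\cdots T_{a_N}=\Delta,$$
where $\Delta$ is the product of the boundary twists. The set $V(C)$ is the orbit of the letters of $A$ under the group generated by their twists.

**Lemma 2.4.** *Let $F\in\mathcal P(C)$ be arbitrary. Take a path from $0$ over which the fibres are smooth, except at the endpoint. Suppose that $t$ has an isolated critical point in the last fibre, at which the total space is smooth. Then the vanishing cycles of this critical point, transported along the path, belong to $V(C)$.*

*Proof.* A generic small perturbation of $F$ in $\mathcal P(C)$ is a Lefschetz pencil, and it Morsifies the critical point. ∎

### 2.3 The monodromy group

**Proposition 2.5.** *If some $d_i$ is at least $5$, then $V(C)$ is the set of all admissible curves. Consequently the twists about the letters of $A$ generate $\mathrm{Mod}(\Sigma)[\phi]$.*

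*Proof.* The second statement follows from the first by Theorem 2.1(1). The curves $C$ of a given multidegree form a connected family, so it suffices to treat one of them.

Order the degrees so that $d_1\ge5$, and induct on $r$. For $r=1$, apply Lemma 2.4 and Theorem 2.2 to the family $y_1^{d_1}-y_2^{d_1}=1-t$.

Assume the result for $C$, and let $m\ge2$ be a further degree. Fix a Lefschetz pencil $F\in\mathcal P(C)$ with fibres $C_t$, and a disc $|t|\le T$ containing its critical values. Let $h(y)$ be a generic polynomial of degree $m$. Then $h\colon C\to\mathbb C$ is a simple branched cover of degree $md$, with $m$ sheets near each end.

Choose $R$ so that, for $|t|\le T$, the singular points of $C_t$ and the critical points of $h|_{C_t}$ lie in $\{|h|<R\}$. Fix $\Lambda>R$, and consider
$$\tilde C=\{(y,z): y\in C,\ z^m=h(y)-\Lambda\}.$$
This is a curve of multidegree $(\mathbf d,m)$.

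*A spine for $\tilde C$.* Join $\Lambda$ to the critical values of $h|_C$ by paths which are disjoint except at $\Lambda$ and avoid the ray $(\Lambda,\infty)$. Each path lifts to an arc $e\subset C$ through the critical point, joining two distinct points of $h^{-1}(\Lambda)$. These arcs are the edges of a connected graph $\mathcal G$ with $md$ vertices, and $C$ is a thickening of $\mathcal G$.

The cover $\tilde C\to C$ is totally ramified at the vertices and trivial away from the slits $h^{-1}[\Lambda,\infty)$. So $\tilde C$ is a thickening of the union of $m$ copies $\mathcal G_1,\dots,\mathcal G_m$ of $\mathcal G$, which share all their vertices. We number the copies by $\arg z$, and write $e_j$ for the copy of $e$ in $\mathcal G_j$.

*Two kinds of vanishing cycles.* Call a subsurface of $\tilde C$ of genus at least $5$ *saturated* if all its admissible curves lie in $V(\tilde C)$.

First apply Lemma 2.4 to the family
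$$F(t,y)=0,\qquad z^m=h(y)-\Lambda.$$
For $|t|\le T$, its part over $\{|h|\le R\}$ consists of $m$ disjoint copies of the original pencil. Hence the letters of $A$ lift to vanishing cycles in the thickening $\Sigma_1$ of $\mathcal G_1$. The function $z$ has a logarithm on this part, so the two framings of $\Sigma_1\cong\Sigma$ are homotopic. By the inductive hypothesis, $\Sigma_1$ is saturated.

Next apply Lemma 2.4 to the family
$$f(y)=0,\qquad z^m=h(y)-\Lambda+t.$$
At each critical point of $h|_C$, the function $t$ has a singularity of the form $z^m-u^2$. Its vanishing cycles include the $A_{m-1}$ chain lying over the corresponding edge $e$. Thus
$$c(e,j)=e_j\cup e_{j+1}\in V(\tilde C)\qquad\text{for all } e \text{ and } 1\le j<m.$$
The curves $c(e,j-1)$ and $c(e,j)$ have intersection number $\pm1$. So do $c(e,1)$ and $c(e',1)$ when $e$ and $e'$ share exactly one vertex, because the half-edges at that vertex occur in the cyclic order $e_1,e_1',e_2,e_2',\dots$.

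*Adding the edges.* Starting from $\Sigma_1$, we attach the remaining edges one at a time, first those of $\mathcal G_2$, then those of $\mathcal G_3$, and so on. When we attach $e_{j+1}$, the curve $c(e,j)$ runs once over the new handle and meets the previous subsurface in the single arc $e_j$. By Theorem 2.1, saturation is preserved provided that this arc is nonseparating.

For $j\ge2$, the arc is nonseparating because the previous subsurface contains $c(e,j-1)$.

For $j=1$, we choose the order of the edges. Each vertex lies on the boundary component of $\Sigma_1$ towards which its slit runs, and each of the $d\ge 5$ components receives $m$ vertices. Since $\mathcal G$ is connected, some edge joins two different boundary components. We attach this edge first, and its arc is nonseparating.

The graph $\mathcal G$ is connected and has at least three vertices. So we can order the other edges so that each edge $e$ shares exactly one vertex with an earlier edge $e'$. The previous subsurface then contains $c(e',1)$, and again the arc is nonseparating.

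It follows that $\tilde C$ is saturated. ∎

## 3 Hurwitz equivalence

### 3.1 Comparing the fibres

From now on $\mathbf d\ne\mathbf e$ are numerically equivalent. We write $Y=Y_{\mathbf d}$ and $Y'=Y_{\mathbf e}$, and use primes for the objects attached to $Y'$.

**Lemma 3.1.** *Each of $\mathbf d$ and $\mathbf e$ has an entry at least $5$, and the common genus $g$ is at least $16$.*

*Proof.* Let $v_2$ and $v_3$ be the $2$-adic and $3$-adic valuations. The sum of
$$(x-1)(x-8)+6v_2(x)+10v_3(x)$$
over the entries $x$ of a multidegree is determined by (1.1). This function vanishes at $2,3,4$, and it is positive at $6$ and for $x\ge8$.

Suppose that all entries of $\mathbf d$ are at most $4$. Then $5$ and $7$ do not divide $d$, so all entries of $\mathbf e$ are at most $4$ as well. But $v_2(d)$, $v_3(d)$ and $k$ determine the multiplicities of $2$, $3$ and $4$. This contradicts $\mathbf d\neq\mathbf e$.

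Finally, one of the two multidegrees has $r\ge2$. Hence $d\ge10$ and $k+1\ge3$, which gives $g\ge16$. ∎

**Lemma 3.2.** *The words $A$ and $A'$ have the same length. There is an orientation-preserving diffeomorphism $\Sigma\to\Sigma'$ taking $\phi$ to a framing homotopic to $\phi'$.*

*Proof.* The length is $\chi(Y)+d-2(2-2g)$, which is determined by (1.1).

The surfaces $\Sigma$ and $\Sigma'$ have the same genus, the same number of boundary components, and the same winding numbers on the boundary. By Kawazumi's classification [15], framings in genus at least $2$ have at most one further invariant. It is defined when the zeros at infinity have even order, that is, when $k$ is odd. It is the Arf invariant of the quadratic form on $H_1(\bar C;\mathbb Z/2)$ given by the winding number plus one.

When $k$ is odd, $\bar C$ is characteristic in $Y$. Its Rokhlin form takes the value $1$ on each vanishing cycle, since the thimble has framing $-1$ and its interior is disjoint from $\bar C$. The two quadratic forms thus agree on a generating set, so they are equal. By Rokhlin's congruence [11], the Arf invariant is $(\operatorname{sign}(Y)-d)/8$ modulo $2$. This is again determined by (1.1). ∎

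We use this diffeomorphism, isotoped to respect the boundary parametrizations, to identify $\Sigma$ with $\Sigma'$. Then $A$ and $A'$ are words of the same length in the admissible curves of $\Sigma$. Both have product $\Delta$. By Proposition 2.5, the letters of each word generate $G=\mathrm{Mod}(\Sigma)[\phi]$.

### 3.2 Powers of a pencil

Let $\mathcal M$ be the monoid of words in the admissible curves, modulo the Hurwitz moves $a\,b=T_a(b)\,a$. Let $\tilde G$ be the group with the same presentation.

**Proposition 3.3.** *For all sufficiently large $m$, we have $A^m=(A')^m$ in $\mathcal M$.*

*Proof.* We first show that $A=A'$ in $\tilde G$. The kernel $K$ of the surjection $\tilde G\to G$ is central, since conjugation by an element of $\tilde G$ permutes the generators through its image in $G$. All generators are conjugate, so length gives an isomorphism $H_1(\tilde G)\cong\mathbb Z$. By (2.1) and the exact sequence
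$$H_2(G)\longrightarrow K\longrightarrow H_1(\tilde G),$$
length is injective on $K$. Hence $A=A'$ in $\tilde G$.

We now pass to $\mathcal M$. The element $A$ is central, because $A\,b=\Delta(b)\,A=b\,A$.

Let $a$ be a letter of $A$. Hurwitz moves give $A=aW$ for some word $W$. The product of $W$ is $T_a^{-1}\Delta$, which fixes $a$, so $Wa=aW$. Therefore
$$A=aW=T_a(W)\,a=T_a(Wa)=T_a(A).$$
These twists generate $G$, so $\gamma(A)=A$ for every $\gamma\in G$. By transitivity, every generator of $\mathcal M$ is a left divisor of $A$.

Inverting the central element $A$ therefore turns $\mathcal M$ into a group, which must be $\tilde G$. So two words which agree in $\tilde G$ agree in $\mathcal M$ after multiplication by a power of $A$. The same holds for $A'$. We obtain $n$ such that
$$A\cdot A^n=A'\cdot A^n,\qquad A\cdot (A')^n=A'\cdot (A')^n\qquad\text{in }\mathcal M.$$
For $m\ge2n$, these relations give $A^m=A^n(A')^{m-n}=(A')^m$. ∎

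## 4 Tropical localization

We fix $m\ge 2$ as in Proposition 3.3. Every construction below is carried out for both $Y$ and $Y'$.

### 4.1 Construction

Choose coordinates so that the critical values of the pencil lie in the interior of $D=\{|t|\le\frac12\}$, and so that $x_2\neq0$ at the base points. We take the reference fibre over $t=\frac12$.

Let $E\subset\mathbb{CP}^{r+3}$ be the cone over $Y$ with its vertex removed. Write $z$ for the new coordinate and $\omega$ for the Fubini–Study form. Let $B\subset E\cap\{z=0\}$ be the set of $d$ base points. Near each of them,
$$w=(x_0,x_1,z)/x_2\in\mathbb C^3$$
is a holomorphic chart of $E$. Consider the surface and the plane curve
$$X_0=\{z^m-x_1^m+x_0^m=0\}\subset E,\qquad \Gamma=\{z^m-x_1^m+x_0^m=0\}\subset\mathbb{CP}^2 .$$
In each chart $w$, the surface $X_0$ is the cone over $\Gamma$. The map
$$\pi=[x_0:x_1:z]\colon X_0\setminus B\to\Gamma$$
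is the pull-back of the pencil by the $m$-fold cover $\Gamma\to\mathbb{CP}^1$. This cover is branched over $|t|=1$, away from the critical values. So $X_0\setminus B$ is smooth and $\pi$ is a Lefschetz fibration.

For a small $\delta$, chosen in Lemma 4.2, let $\chi$ be a function of $|w|$ which equals $1$ near $B$ and is supported in the balls $|w|<\delta$. Define
$$X_{\epsilon,s}=\{z^m-x_1^m+x_0^m=\epsilon\,(1-s+s\chi)\,x_2^m\}\subset E,\qquad 0\le s\le1 .$$

**Lemma 4.1.** *For small $\epsilon>0$, the surface $X=X_{\epsilon,1}$ is a symplectic submanifold of $(E,\omega)$, symplectomorphic to $Y_{(\mathbf d,m)}$.*

*Proof.* Where $\chi=1$, the surface $X_{\epsilon,s}$ is a smooth complex level set of the Fermat polynomial in $w$. Elsewhere it is $C^1$-close to a compact part of the complex manifold $X_0\setminus B$, uniformly in $s$. So all the $X_{\epsilon,s}$ are symplectic, and Moser's theorem applies. The surface $X_{\epsilon,0}$ is a smooth complete intersection of multidegree $(\mathbf d,m)$. ∎

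The localized surface $X$ consists of two kinds of pieces. Outside the balls $|w|<\delta$ it is equal to $X_0$. Inside these balls it does not depend on $Y$.

### 4.2 A diffeomorphism

**Lemma 4.2.** *There are a diffeomorphism $\Phi\colon X_0\setminus B\to X_0'\setminus B'$ and an isotopy $\theta_u$ of $\Gamma$, with $\theta_0=\mathrm{id}$, which have the following properties.*

1. *We have $\pi'\circ\Phi=\theta_1\circ\pi$, and $\Phi$ preserves the orientation of the fibres.*
2. *The map $\Phi$ is holomorphic near the critical points of $\pi$.*
3. *For some $\delta>0$, we have $\Phi=\hat\theta_1$ on each ball $|w|\le4\delta$. Here $\hat\theta_u$ is a family of $\mathbb C^*$-equivariant, norm-preserving lifts of $\theta_u$ to the punctured cone, with $\hat\theta_0=\mathrm{id}$.*

*Proof.* Neither pencil has critical points over the disc $\mathbb{CP}^1\setminus\operatorname{int}D$. So the identification $\Sigma\cong\Sigma'$ extends to a bundle isomorphism $\Phi_0$ over this disc, equal to the identity in the charts at the base points.

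The preimage of $D$ in $\Gamma$ consists of $m$ disjoint discs, and $\Phi_0$ pulls back to their complement. Choose a single disc $\hat D\subset\Gamma$ containing all of them. Join a point of $\partial\hat D$ to the $m$ preimages of $\frac12$ by disjoint paths outside the $m$ discs. Transport along these paths is compatible with $\Phi_0$. It identifies each reference fibre with $\Sigma$ up to boundary twists, which act trivially on curves. The two fibrations over $\hat D$ are therefore described by the words $A^m$ and $(A')^m$.

These words are Hurwitz equivalent by Proposition 3.3. The classification of Lefschetz fibrations over a disc (see [14]) gives an isomorphism over $\hat D$ with the following features:

- it covers a diffeomorphism $\theta_1$ which is the identity near $\partial\hat D$;
- it is the identity in holomorphic Morse charts at the critical points;
- it is a product near the horizontal boundary, in a unitary trivialization of $\mathcal O_\Gamma(-1)$ over $\hat D$;
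- it agrees with $\Phi_0$ on one fibre over $\partial\hat D$.

The identity component of $\mathrm{Diff}(\Sigma,\partial\Sigma)$ is contractible. So after an isotopy, this isomorphism agrees with $\Phi_0$ over all of $\partial\hat D$, and the two glue to give $\Phi$. Finally, $\theta_1$ is isotopic to the identity relative to $\partial\hat D$. We lift this isotopy using the same trivialization. ∎

On $|w|\le2\delta$ we now replace $\Phi$ by $\hat\theta_{u(|w|)}$, where $u=0$ for $|w|\le\delta$ and $u=1$ near $|w|=2\delta$. The new map is the identity in the charts $|w|\le\delta$. It therefore defines a diffeomorphism $\Phi\colon X\to X'$.

### 4.3 Moser's argument

Let $\sigma$ be the Fubini–Study form of $\mathbb{CP}^2$. Let $\alpha$ be the standard connection form on $\mathbb C^3\setminus0$, normalized so that $d\alpha$ is the pull-back of $\sigma$. Choose a function $\rho(|w|)$ which is a positive multiple of $|w|^2$ near $0$, has $\rho'>0$ on $(0,3\delta)$, and equals $1$ for $|w|\ge3\delta$. Define a form near $X_0$ in $E$ by
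$$\beta=d(\rho\alpha)\ \text{ on the balls } |w|\le 4\delta,\qquad \beta=\pi^*\sigma\ \text{ elsewhere}.$$
This is the curvature of a smooth metric on $\mathcal O(1)$, so $[\beta]=[\omega]$. It is semipositive everywhere, and it is Kähler on $|w|<3\delta$.

The surface $X$ is complex except on a fixed compact shell in $|w|<\delta$. On that shell it is $C^1$-close to $X_0$. After decreasing $\epsilon$, we may therefore assume two things. First, $\beta$ is symplectic on $X\cap\{|w|<3\delta\}$. Second, $\beta+\kappa\omega$ is symplectic on $X$ for every $\kappa>0$. We assume the same for $X'$.

For $0\le\tau\le1$, consider the closed forms on $X$ given by
$$\beta_\tau=(1-\tau)\beta+\tau\,\Phi^*\beta',\qquad \eta_\tau=(1-\tau)\omega+\tau\,\Phi^*\omega' .$$

**Lemma 4.3.** *The forms $\beta_\tau$ and $\eta_\tau$ all lie in the class $[\omega]$. For small $\kappa>0$, the forms $\beta_\tau+\kappa\eta_\tau$ are symplectic for all $\tau$.*

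*Proof.* The $1$-form $\rho\,(\Phi^*\alpha-\alpha)$ vanishes on $|w|\le\delta$. For $|w|\ge3\delta$ it is the pull-back of a $1$-form on $\Gamma$, the same for all $d$ balls, whose differential is $\theta_1^*\sigma-\sigma$. So it extends to a primitive of $\Phi^*\beta'-\beta$ on $X$. This proves the first statement.

For the second statement we consider three regions.

- On $|w|\le\delta$, we have $\beta_\tau=\beta$, so $\beta_\tau^2>0$.
- On $\delta\le|w|<3\delta$, we have $\beta_\tau=d(\rho\alpha_\tau)$ with $\alpha_\tau=(1-\tau)\alpha+\tau\Phi^*\alpha$. This is a connection form for the circle action, so $(d\alpha_\tau)^2=0$. On each level set of $|w|$, its curvature is the area form $(1-\tau)\sigma+\tau\theta_u^*\sigma$ on $\Gamma$. Hence $\beta_\tau^2=2\rho\,d\rho\wedge\alpha_\tau\wedge d\alpha_\tau>0$.
- On the rest of $X$, the form $\beta_\tau$ is the pull-back of an area form on $\Gamma$, and $\eta_\tau$ is positive on the fibres of $\pi$. So $\beta_\tau\wedge\eta_\tau>0$ away from the critical points. Near a critical point, $\eta_\tau$ is Kähler by Lemma 4.2(2).

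Thus $\beta_\tau^2\ge0$ everywhere. Moreover, $X\times[0,1]$ is covered by three open sets. On the first, $\beta_\tau^2>0$. On the second, $\beta_\tau\wedge\eta_\tau>0$. On the third, $\beta_\tau\wedge\eta_\tau\ge0$ and $\eta_\tau^2>0$. By compactness,
$$(\beta_\tau+\kappa\eta_\tau)^2=\beta_\tau^2+2\kappa\,\beta_\tau\wedge\eta_\tau+\kappa^2\eta_\tau^2>0$$
for small $\kappa$. ∎

*Proof of Theorem 1.1.* The straight segments joining the forms
$$\omega,\qquad \frac{\beta+\kappa\omega}{1+\kappa},\qquad \Phi^*\frac{\beta'+\kappa\omega'}{1+\kappa},\qquad \Phi^*\omega'$$
in this order consist of cohomologous symplectic forms on $X$. By Moser's theorem, $(X,\omega)$ and $(X',\omega')$ are symplectomorphic. Lemma 4.1 completes the proof. ∎

## 5 The $abc$-surfaces

### 5.1 Background

The surface $S_{a,b,c}$ is a smooth bidouble cover
$$z^2=f(x,y),\qquad w^2=g(x,y)$$
of $\mathbb{CP}^1\times\mathbb{CP}^1$, where $f$ and $g$ have bidegrees $(2a,2b)$ and $(2c,2b)$. It lies in the total space of $\mathcal O(a,b)\oplus\mathcal O(c,b)$, and it is simply connected. Its canonical bundle is the pull-back of $\mathcal O(a+c-2,2b-2)$, which is ample in our range.

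Let $f_0(y)=\prod_{j=1}^{2b}(y-j)$ and $g_0(y)=f_0(-y)$. In this section, $C$ denotes the closed curve $\{z^2=f_0,\ w^2=g_0\}$. It has the automorphism
$$\psi(y,z,w)=(-y,w,z).$$
For generic $f$ and $g$, the projection $x\colon S_{a,b,c}\to\mathbb{CP}^1$ has nondegenerate critical points. We may take $C$ as its reference fibre.

**Theorem 5.1** (Catanese–Wajnryb [8]).

1. *If $a,b,c-1\ge2$, then the mapping class of $\psi$ lies in the group generated by the twists about the vanishing cycles of $S_{a,b,c-1}\to\mathbb{CP}^1$.*
2. *For every $n$ there are $n$ surfaces $S_{a,b,c}$, with $a,b,c\ge 2$ and the same values of $b$ and $a+c$, which are pairwise not deformation equivalent.*

Part (1) is the computation on which their diffeomorphism rests.

### 5.2 Localization

We start from the singular equations
$$(z^2,w^2)=(x^2f_0,\ g_0)\ \text{ for } S_{a+1,b,c-1},\qquad (z^2,w^2)=(f_0,\ x^2g_0)\ \text{ for } S_{a,b,c}. \tag{5.1}$$
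Over $x\ne0$, divide $z$ by $x$ in the first case and $w$ by $x$ in the second. This identifies both ambient spaces with that of $S_{a,b,c-1}$, and both surfaces with a product with $C$. Over $x\neq\infty$, the formula for $\psi$ identifies the two ambient spaces and exchanges the two sets of equations.

On each ambient space we use the form
$$\omega=\omega_1+\omega_2+\kappa\,dd^c\big(|z|^2+|w|^2\big).$$
Here $\omega_1$ and $\omega_2$ are Fubini–Study forms in $x$ and $y$, of areas $a+c-2$ and $2b-2$. Each norm is the product of a Fubini–Study norm in $y$ and a norm in $x$. We choose the norms in $x$ as follows:

- for $S_{a,b,c-1}$, they are both the trivial norm over $|x|\le4$;
- the first identification preserves them over $|x|\ge\frac14$;
- the second identification preserves them over $|x|\le4$.

For small $\kappa$, the form $\omega$ is Kähler on a disc bundle containing all the surfaces below. It restricts to the canonical class on $S_{a+1,b,c-1}$ and $S_{a,b,c}$.

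Let $\chi_-$ equal $1$ for $|x|\le\frac13$ and $0$ for $|x|\ge\frac12$. Let $\chi_+$ equal $0$ for $|x|\le2$ and $1$ for $|x|\ge3$. Add $\chi_-u_-+\chi_+u_+$ to the right-hand sides of (5.1), where $u_-$ and $u_+$ are small pairs of holomorphic sections.

The resulting surface is $C^1$-close to the product over $\frac14\le|x|\le4$, and it is complex elsewhere. So it is symplectic whenever it is smooth. The pairs $(u_-,u_+)$ for which it is smooth form an open set containing the complement of a proper algebraic subset. This set is therefore connected. When $u_-=u_+$, we may also deform $\chi_-+\chi_+$ linearly to $1$. By Moser's theorem, every smooth surface in this family carries the canonical symplectic structure.

We now choose the perturbations.

- For $u_+$, take in both cases the same generic perturbation of the product, viewed in the ambient space of $S_{a,b,c-1}$ and vanishing at $x=0$.
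- For $u_-$, take $(\epsilon q(y),0)$ in the first case and $(0,\epsilon q(-y))$ in the second, with $q$ generic of degree $2b$.

Both surfaces are then smooth, and each is a symplectic product over $\frac12\le|x|\le2$. Cut them along $|x|=1$. The two outer pieces are the same manifold $W_+$, and $\psi$ identifies the two inner pieces with one manifold $W_-$.

For an area-preserving diffeomorphism $\gamma$ of $C$, let $M_\gamma$ be the symplectic manifold obtained by gluing $W_-$ to $W_+$ by $\mathrm{id}\times\gamma$. We have shown that
$$S_{a+1,b,c-1}\cong M_{\mathrm{id}},\qquad S_{a,b,c}\cong M_\psi. \tag{5.2}$$
In particular, the symplectic class of both manifolds is $-c_1$.

### 5.3 Completing the argument

**Lemma 5.2.** *There is an area-preserving diffeomorphism $\gamma$ of $C$, isotopic to $\psi$, such that $M_{\mathrm{id}}$ and $M_\gamma$ are symplectomorphic.*

*Proof.* Collapse the circles of the boundary $S^1\times C$ of $W_+$. This gives a closed symplectic manifold $\overline W$, in which $C$ has a product neighbourhood. It fibres over the sphere with symplectic fibres, and its vanishing cycles are those of $S_{a,b,c-1}$.

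Several critical points may lie in one fibre. Near each of them, add to $x$ a small constant multiplied by a cutoff function. This separates the critical values and keeps the fibres symplectic. By Theorem 5.1(1), there is now a loop of smooth fibres, based at $C$, whose monodromy is isotopic to $\psi$.

An isotopy of closed symplectic submanifolds extends to an ambient symplectic isotopy (see [2]). Let $\Psi$ be the endpoint of the extension of our loop, and let $\gamma=\Psi|_C$. Then $\gamma$ is isotopic to $\psi$. The fibration trivializes the normal bundles along the whole loop, so $\Psi$ preserves the normal framing of $C$ up to homotopy. By the symplectic neighbourhood theorem, we may arrange that $\Psi=\mathrm{id}\times\gamma$ near $C$.

Thus $\Psi$ induces a symplectomorphism of $W_+$ which equals $\mathrm{id}\times\gamma$ near the boundary. Together with the identity of $W_-$, it identifies $M_{\mathrm{id}}$ with $M_\gamma$. ∎

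*Proof of Theorem 1.3.* Join $\gamma$ to $\psi$ by an area-preserving isotopy $\gamma_s$, generated by closed $1$-forms $\lambda_s$ on $C$. We may choose the isotopy so that $[\lambda_s]$ is independent of $s$.

Identify the manifolds $M_{\gamma_s}$ with one another by running the isotopy across the product collar. This gives symplectic forms $\omega_s$ on a single manifold. Their derivative in $s$ is supported in the collar, and its class is that of $\pm\,d\nu\wedge\lambda_s$, where $\nu(|x|)$ increases from $0$ to $1$ across the collar. So $[\omega_s]$ is an affine function of $s$.

By (5.2) and Lemma 5.2, this class equals $-c_1$ at both endpoints. The first Chern class does not depend on $s$, so $[\omega_s]$ is constant. Moser's theorem gives $M_\gamma\cong M_\psi$, and therefore
$$S_{a+1,b,c-1}\cong M_{\mathrm{id}}\cong M_\gamma\cong M_\psi\cong S_{a,b,c}. \qquad ∎$$

This symplectomorphism is not required to respect the maps to $\mathbb{CP}^1\times\mathbb{CP}^1$. So there is no conflict with [7], whose invariant distinguishes the branch curves of these maps.
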